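\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}\newcommand{\cX}{\mathcal X}
\newcommand{\smin}{s_{\min}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}\newcommand{\gap}{\mathrm{gap}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}\enspace}
\title[Below the singularity scale]{The smallest singular value of a random sign matrix:\\ below the singularity scale}
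\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
An $n\times n$ matrix $A$ of independent uniform signs is singular with probability $2^{-n+o(n)}$, and the known lower-tail estimates for $\smin(A)$ stop at that scale. We show that the linear law continues to super-exponentially small thresholds once the singular matrices are set aside. For an absolute $c_0>0$ and large $n$,
\[
 \PP\bigl(0<\smin(A)\le t\,n^{-1/2}\bigr)\le t\qquad(t\ge n^{-c_0n}),
\]
and this probability is $(1+o(1))t$ if also $t\to0$. Thus the Spielman--Teng inequality holds with the singularity probability itself as the additive term, up to an error $n^{-c_0n}$. The range of the asymptotic is optimal apart from the value of $c_0$. The proof uses sumset inequalities for entropy to show that the coordinates of a kernel lattice are almost uniformly distributed. A second-moment estimate over a corner of the matrix then recovers the exact constant.
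\end{abstract}
\maketitle

\section{Introduction}
\subsection{The result}
Throughout, the entries of the $n\times n$ matrix $A$ are independent and uniform on $\{-1,1\}$, and $X_n=\sqrt n\,\smin(A)$. Spielman and Teng \cite{st} conjectured that $\PP(X_n\le t)\le t+e^{-cn}$. This was recently proved by He and Cheng \cite{hc} and, independently, by Gong \cite{gong}. The second term is there because $A$ may be singular. In the existing proofs it also absorbs every invertible matrix whose smallest singular value is below $2^{-n}$. We show that these matrices obey the linear law too.

\begin{theorem}\label{th:main}
There are absolute constants $c_0>0$ and $n_0$ such that for $n\ge n_0$,
\[
 \PP(0<X_n\le t)\le t\qquad\text{for all }t\ge n^{-c_0n}.
\]
Hence $\PP(X_n\le t)\le t+\PP(\det A=0)+n^{-c_0n}$ for every $t\ge0$. Moreover, if $\varepsilon_n\to0$, then
\[
 \PP(0<X_n\le t)=(1+o(1))\,t\qquad\text{uniformly for }n^{-c_0n}\le t\le\varepsilon_n .
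\]
\end{theorem}

The new estimate behind this is that the slope of the distribution function does not change across the singularity scale.

\begin{theorem}\label{th:flat}
For $c_0=10^{-6}$, large $n$, and $n^{-c_0n}\le t,t'\le\exp(-n^{0.98})$,
\[
 \left|\frac{\PP(0<X_n\le t)}{t}-\frac{\PP(0<X_n\le t')}{t'}\right|\le Cn^{-10}.
\]
\end{theorem}

By Cramer's rule and Hadamard's inequality, an invertible sign matrix has $X_n\ge n^{-n/2}$. So the linear asymptotic must fail at some scale $n^{-\Theta(n)}$, and only the constant $c_0$ can be improved. An additive error $e^{-Cn}$ controls moments of $\|A^{-1}\|$ only of order $O(1/\log n)$. Theorem~\ref{th:main} gives moments of fixed order.

\begin{corollary}\label{co:mom}
For $0<p<2c_0$,
\[
 n^{-p/2}\,\E\bigl[\|A^{-1}\|^p\bigm|\det A\ne0\bigr]\longrightarrow\int_0^\infty t^{-p}(1+t)e^{-t-t^2/2}\,dt .
\]
In contrast, $\E[\|A^{-1}\|\mid\det A\neq0]\ge(c_0-o(1))\,n^{3/2}\log n$.
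\end{corollary}

\subsection{Previous work}
Rudelson and Vershynin \cite{rv08} proved $\PP(X_n\le t)\le Ct+e^{-cn}$, and Tao and Vu \cite{tv} found the limit law of $X_n$. Sah, Sahasrabudhe and Sawhney \cite{sss} obtained the asymptotic $(1+o(1))t$ for $e^{-cn}\le t=o(1)$. He and Cheng \cite{hc} showed that the slope at small scales is at most $1-1/(2n)+O(n^{-1.02})$.

The additive term has also been sharpened. Tikhomirov \cite{tik} reduced it to $(1/2+o(1))^n$. Hu, Song and Wu \cite{hsw} reduced it to $(2+o(1))n^22^{-n}$, which they showed to be the singularity probability. Both bounds have linear term $Ct$. The closest result to ours is Gong's \cite[Theorem 1.1]{gong}, which gives $\PP(X_n\le t)\le t$ for $t\ge2^{-n+Cn^{1-\alpha}}$. All of these stop at $2^{-n}$. The same barrier for the point probabilities of $\det A$ is discussed by Vu \cite[Conjecture 6.8]{vu} and Sahasrabudhe \cite{sah}.

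Several of our tools come from elsewhere. Transferring a slope between scales is the strategy of \cite{sss,hc}. Producing near-independence by revealing a random number of variables is the pinning method \cite{mon,rt}, applied to kernels of random matrices in \cite{cegh}. The sumset inequalities for entropy are those of Ruzsa \cite{ruz} and Tao \cite{tao}, and binary expansion was used for sums of dilates by Bukh \cite{bukh}. Lemma~\ref{le:struct} adapts the nets of \cite{rv08,rv09}. Lemma~\ref{le:tame} treats primes as in work on random cokernels \cite{nw}.

\subsection{Why the proof resamples a corner}
Given all rows but one, every event has conditional probability zero or at least $2^{-n}$. We therefore resample a $k\times m$ corner, with $km$ much larger than $n\log n$. Let $B$ consist of the first $n-k$ rows, let $V=\ker B$, and let $g_j$ be the projection of $e_j$ onto $V$. A change in column $j$ of the corner changes the restriction of the last $k$ rows to $V$ by a rank-one matrix $\eta g_j^\top$. The $g_j$ lie in a very fine lattice. We show that they behave like independent uniform points of it.

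\step{Why are the $g_j$ spread out?}
An additional row projects to a signed sum of all the $g_j$. Trade one coordinate for such a sum, and then make the same trade in the transposed matrix. The net effect is to enlarge the matrix by one row and one column, and neither trade can lower the entropy by much. The total entropy is bounded, so at some size the sum has hardly more entropy than one summand. The law of $g_j$ then has small doubling. But $O(\log n)$ rows, combined with binary weights, are already equidistributed in the lattice. Hence $g_j$ has nearly maximal entropy. This argument survives conditioning on an event of probability $\exp(-n^{1.01})$.

\step{How can an entropy bound give the exact constant?}
The bound loses a factor $e^{o(n)}$ for each vector. As a function of a single $g_j$, however, the average over the corner agrees at the fine and coarse scales outside a set of density $n^{-cn}$. The loss is too small to let many of the $g_j$ fall into such sets.

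\step{Where is invertibility used?}
An exact dependence among a few rows survives too many changes of the corner to be averaged away. In an invertible integer matrix, a very accurate near-dependence must involve many rows. With probability $1-n^{-cn}$ it then has no arithmetic structure.

\subsection{A guide to the proof}\leavevmode\par
\medskip\noindent
\begin{tabular}{@{}p{.22\linewidth}p{.74\linewidth}@{}}
\hline
\textbf{Estimate}&\textbf{Inputs and conclusion}\\\hline
Incompressibility&Lemmas~\ref{le:tame}, \ref{le:ent} and \ref{le:step} show that the $g_j$ seldom fall into small predictable sets (Proposition~\ref{pr:inc}).\\
Few resonances&A lattice-point count and Proposition~\ref{pr:inc} show that different corners rarely share a frequency (Proposition~\ref{pr:res}).\\
Flatness&Proposition~\ref{pr:res} bounds a variance. Proposition~\ref{pr:inc}, Corollary~\ref{co:struct} and Lemma~\ref{le:stop} turn that bound into Proposition~\ref{pr:flat}.\\\hline
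\end{tabular}

\medskip\noindent\textbf{How the parameters are chosen.} Put $\gamma=1/250$ and
\begin{gather*}
 k=\lfloor n^{0.2}\rfloor,\qquad d=\lfloor n^{0.03}\rfloor,\qquad m=2d\lfloor n^{0.87}\rfloor,\qquad r=\lfloor n^{0.7}\rfloor,\qquad h=3n\log n,\\
 \lambda=n^{\gamma n/(10d)},\qquad N=n^{\gamma n/200},\qquad \tau_0=\lambda^{-3},\qquad \tau_*=N^{-1/3},\qquad \delta=\exp(-n^{0.15}).
\end{gather*}
The thresholds for $\smin(A)$ lie in $[\tau_*,\tau_0]$, and the frequencies to be controlled lie in $[\lambda,N]$. Note that $m\asymp n^{0.9}$, $\log\lambda\asymp n^{0.97}\log n$ and $\lambda^{d/2}=N^{10}$.

\medskip\noindent\textbf{External inputs.} Theorem~\ref{th:flat} uses the estimates of Section~\ref{sec:quoted} and standard concentration inequalities. The results of \cite{hc,gong,sss,tv} enter only in Section~\ref{sec:end}.

\subsection{Notation}
The dimension $n$ is always large, and $c,C$ are positive absolute constants that may change. We write $\BB_R$ for the centered Euclidean ball of radius $R$, and $s_1\le s_2\le\cdots$ for singular values. The symbol $\avg$ denotes a uniform average, $H$ is Shannon entropy in nats, and $\mathrm I$ is mutual information. The matrix $B$ consists of the first $n-k$ rows of $A$, and $I$ indexes the last $k$ rows. We identify $\R^k$ with $\R^I\subset\R^n$. A \emph{direction} is a nonzero vector in $\{0,\pm2\}^k$.

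\section{Preliminaries}
\subsection{Quoted estimates}\label{sec:quoted}
For a uniform sign vector $\xi$, let $\cL(y,\rho)=\sup_z\PP(|\langle\xi,y\rangle-z|\le\rho)$. Erd\H os's inequality \cite{erd} gives $\cL(y,\rho)\le C/\sqrt\sigma$ when $\sigma$ coordinates of $y$ have modulus at least $\rho$. Esseen's inequality \cite{ess} gives, for $y\in\R^j$,
\begin{equation}\label{eq:ess}
 \cL(y,\rho)\le C\rho\int_0^{1/\rho}\exp\bigl(-\dist(\theta y,\Z^j)^2\bigr)\,d\theta .
\end{equation}
By Henk's theorem \cite{henk}, a lattice with successive minima $\lambda_1,\dots,\lambda_j$ has at most $2^j\prod_i(1+2R/\lambda_i)$ points in $\BB_R$.

\begin{proposition}[Rudelson--Vershynin \cite{rv08,rv09}]\label{pr:RV}
Let $B_j$ consist of the first $n-j$ rows of $A$, where $1\le j\le n/2$. For all $\varepsilon\ge0$:
\begin{enumerate}
\item[(a)] $\PP(X_n\le\varepsilon)\le C\varepsilon+e^{-cn}$;
\item[(b)] $\PP(\smin(B_j)\le\varepsilon/\sqrt n)\le(C\varepsilon)^{j+1}+e^{-cn}$;
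\item[(c)] for $B_1$ outside a fixed set of probability $e^{-cn}$, the last row is within distance $\varepsilon$ of the row space of $B_1$ with conditional probability at most $C\varepsilon+e^{-cn}$.
\end{enumerate}
\end{proposition}
For this form of (c), see \cite[Proposition 2.5 and Corollary 2.7(a)]{hc}.

\subsection{Kernel lattices}
Let $D$ be a sign matrix with $b\le2n$ columns. Put $V=\ker D$ and $\Lambda=V\cap\Z^b$, and let $\Delta=\Delta(D)$ be the covolume of $\Lambda$. It equals the covolume of the lattice of integer points in the row space, so $\Delta\le(2n)^n$. The projections $g_j$ of the $e_j$ onto $V$ generate the dual lattice $G$, which has covolume $1/\Delta$ and covering radius at most $n$. Comparing volumes,
\begin{equation}\label{eq:count}
 \Delta\le|G\cap\BB_R|\le(4R)^{\dim V}\Delta\qquad(R\ge2n).
\end{equation}

Choose $\dim V$ of the $g_j$ that span the largest volume. A \emph{chart} is a coordinate system in which these vectors, in any order and with any signs, form the standard basis. In a chart every $g_j$ has coordinates in $[-1,1]$. Any $z\in V$ has coordinates at most $\sqrt b\,|z|$, since $z=\sum_jz_jg_j$. The lattice $G$ contains $\Z^{\dim V}$ with index at most $\Delta$. By Hermite normal form there are at most $e^{Ch\dim V}$ such lattices.

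\subsection{Fresh columns}
Let $\mathcal P_a\subset\Z^a$ consist of the vectors whose coordinates all have the same parity. A sign matrix $D$ with $a$ rows is \emph{full} if its columns generate $\mathcal P_a$ and $|D^\top u|\ge n^{-3}|u|$ for all $u$. The maximal minors of a full matrix have greatest common divisor $2^{a-1}$, so
\begin{equation}\label{eq:full}
 \Delta(D)=2^{1-a}\det(DD^\top)^{1/2}.
\end{equation}
Call $B$ \emph{tame} if every $a\times b$ submatrix of $B$ or $B^\top$ with $a\le b$ becomes full, with probability at least $1-e^{-\sqrt n}$, when $r$ independent uniform sign columns are appended.

\begin{lemma}\label{le:tame}
$\PP(B\text{ is not tame})\le\exp(-n^{1.1})$.
\end{lemma}
\begin{proof}
\emph{Submatrices have few defects.} Put $r_0=\lceil n^{0.6}\rceil$ and fix a submatrix $D$. In the basis $(1,\dots,1),2e_2,\dots,2e_a$ of $\mathcal P_a$, a random column is, up to sign, a $1$ followed by independent uniform elements of $\{0,-1\}$. For every prime $p$ it therefore lies in a given subspace of codimension $j$ in $\mathcal P_a/p\mathcal P_a$ with probability at most $2^{-j}$. If the columns span a subspace of codimension at least $r_0$, then $r_0$ of them lie in the span of their predecessors. This has probability at most $2^{n-r_0^2}$. All primes above $n^n$ give the rational rank, so a union over $p\le2n^n$ covers every prime.

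Suppose next that $|D^\top u|\le|u|/n$ on a subspace of dimension $r_0$. Choosing a maximal minor gives a basis of this subspace that is standard on some $r_0$ coordinates and has entries at most one. So $r_0$ rows of $D$ are within distance one of the span of the remaining rows, which has codimension at least $r_0$. By the Hanson--Wright inequality \cite{hw}, this has probability at most $2^n(2e^{-cr_0})^{r_0}$. After a union bound over $D$, neither defect occurs with probability at least $1-\exp(-n^{1.1})$.

\step{Fresh columns remove the defects.} A fresh column leaves a given proper subspace with probability at least $1/2$. The first $\lfloor r/2\rfloor$ fresh columns therefore make the rank $a$, except with probability $e^{-cr}$. The lattice then generated has index at most $n^n$ in $\mathcal P_a$. For each of the at most $n^2$ prime factors of this index, the remaining columns complete the span modulo that prime, except with probability $e^{-cr}$.

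Let $U$ be spanned by the left singular vectors of $D$ with singular value at most $1/n$, so $\dim U<r_0$. Let $Y$ be the matrix of fresh columns. For a fixed unit $u$ we have $\PP(|Y^\top u|\le1)\le e^{-cr}$. An $n^{-2}$-net then gives $|Y^\top u|\ge|u|/2$ on $U$, except with probability $e^{-cr}$. If a unit vector $u$ has distance at least $n^{-2}$ from $U$, then $|D^\top u|\ge n^{-3}$. Otherwise $|Y^\top u|\ge1/4$.
\end{proof}

\subsection{Arithmetic structure}
Put $\sigma=\lceil n^{\gamma/2}\rceil$, $\delta_0=\exp(-n^\gamma)$ and $\alpha_0=n^{1/2-3\gamma}$.

\begin{lemma}\label{le:struct}
Fix a subspace $E\subset\R^n$ of dimension at most $d+1$. With probability at least $1-n^{-\gamma n/5}$, no unit vector $w$ satisfies all of the following.
\begin{enumerate}
\item[(i)] At least $\sigma$ coordinates of $w$ have modulus at least $\delta_0$.
\item[(ii)] $\dist(\theta w,\Z^n)\le\alpha_0$ for some $\theta\in[\exp(n^{2\gamma}),\lambda^2]$.
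\item[(iii)] $\dist(Aw,E)\le\lambda^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\|A\|\le n^{1/2+\gamma/50}$, which fails with probability $\exp(-cn^{1+\gamma/25})$. For fixed $y$ and $\rho>0$,
\begin{equation}\label{eq:tens}
 \PP\bigl(\dist(Ay,E)\le\rho\sqrt n\bigr)\le(C+Cn|y|/\rho)^{d+1}\,(C\cL(y,\rho))^n .
\end{equation}
To see this, take a $\rho\sqrt n$-net of $E\cap\BB_{n|y|}$ and cover each ball of radius $2\rho\sqrt n$ by $C^n$ cubes of side $\rho$. Let $\zeta_j$ be the norm of $w$ after its $j$ largest coordinates are removed, and put $j_0=\lfloor n^{1-2\gamma}\rfloor$.

\step{A small tail.} The vectors with (i) and $\zeta_{j_0}\le\delta_0/n^2$ contain a $3\delta_0/n^2$-net of size $\exp(Cj_0n^\gamma)=e^{o(n)}$. If (iii) holds for $w$, the nearest net point $y$ has $\dist(Ay,E)\le\delta_0$. By \eqref{eq:tens} with $\rho=\delta_0$ and Erd\H os's inequality, this class contributes at most $e^{o(n)}(C/\sqrt\sigma)^n=n^{-(\gamma/4-o(1))n}$.

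\step{A large tail.} Now let $\zeta_{j_0}>\delta_0/n^2$, and put $\alpha=n^{1/2-2\gamma}$. For some $j<j_0$, all coordinates outside the set $T$ of the $j$ largest are at most $\zeta_j/\alpha$ in modulus. Otherwise $\zeta_{j_0}^2\le(1-\alpha^{-2})^{j_0}\le\exp(-n^{2\gamma}/2)$. Write $\zeta=\zeta_j$. For $0\le\theta\le\alpha/(2\zeta)$ we have $\dist(\theta w,\Z^n)\ge\theta\zeta$. Let $\Theta$ be the least $\theta\ge\alpha/(2\zeta)$ with $\dist(\theta w,\Z^n)\le\alpha_0$. By (ii), $\Theta\le\lambda^2$. Since $e^{-\alpha_0^2}\le\lambda^{-2}$, inequality \eqref{eq:ess} gives $\cL(\Theta w,1)\le C/(\Theta\zeta)$.

Classify the vectors $\Theta w$ by $T$, by the power of two $R$ with $R\le\Theta\zeta<2R$, and by the nearest integer point $z$. Here $R\ge\alpha/4$. The coordinates of $z$ in $T$ are at most $CRn^2/\delta_0$, and the others have norm at most $CR$. So for given $T$ and $R$ there are at most $C^n(1+R/\sqrt n)^n$ classes. Fix one vector $y$ in each class. Any two members of a class are within $2\alpha_0$. Hence (iii) for a member implies $\dist(Ay,E)\le\rho\sqrt n$ with $\rho=3\alpha_0n^{\gamma/50}$. Also $\cL(y,\rho)\le C\rho/R$. Summing \eqref{eq:tens} over the classes gives at most
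\[
 \lambda^{3d}(C\rho/\alpha)^n=n^{(3/10+1/50-1+o(1))\gamma n}.\qedhere
\]
\end{proof}

Call $A$ \emph{sound} if, for every $E$ spanned by at most $d+1$ directions, the lattice $\{w\in\Z^n:Aw\in E\}$ has fewer than $d/2$ independent vectors of norm at most $\lambda$. Call a vector $u\in\R^n$ \emph{diffuse} if $\cL(u_I,\delta)\le\exp(-n^{0.13})$.

\begin{corollary}\label{co:struct}
For $\tau\le\tau_0$, let $\mathcal G_\tau$ be the event that $0<\smin(A)\le\tau$, that $A$ is sound, and that some unit least left singular vector is diffuse. Then
\[
 \PP(\mathcal G_\tau)\ge(1-n^{-20})\,\PP(0<\smin(A)\le\tau)-n^{-\gamma n/6}.
\]
\end{corollary}
\begin{proof}
\emph{Soundness.} Suppose the lattice for $E$ contains $\lceil d/2\rceil$ independent vectors of norm at most $\lambda$. A vertex of the intersection of their span with $[-1,1]^n$ has at least $d/2$ coordinates $\pm1$. Multiply it by $n^2\lambda$ and round to a lattice point $w$, with error at most $d\lambda$. Then $w/|w|$ satisfies (i)--(iii) with $\theta=|w|$. There are only $e^{o(n)}$ choices of $E$.

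\step{Diffuseness.} Let $0<\smin(A)\le\tau_0$ and let $u$ be a unit least left singular vector. Any $\sigma$ rows of $A$ have Gram determinant at least one, and hence least singular value at least $n^{-\sigma}$. Since $\tau_0+n^2\delta_0$ is much smaller than $n^{-\sigma}$, the vector $u$ satisfies (i). Apply Lemma~\ref{le:struct} to $A^\top$ with $E=0$. Outside its exceptional event, $u$ fails (ii). For a uniform $k$-set $I'$ and $\theta$ in the range of (ii), Maclaurin's inequality gives
\[
 \E_{I'}\exp\bigl(-\dist(\theta u_{I'},\Z^k)^2\bigr)\le\Bigl(\frac1n\sum_ie^{-\dist(\theta u_i,\Z)^2}\Bigr)^k\le\exp\bigl(-k\alpha_0^2/(2n)\bigr).
\]
Here $k\alpha_0^2/n\asymp n^{0.176}$. By \eqref{eq:ess}, $\E_{I'}\cL(u_{I'},\delta)\le\exp(-n^{0.14})$. Markov's inequality and exchangeability of the rows finish the proof.
\end{proof}

\subsection{A stopping lemma}
Let $\Omega=\Omega_0\times\dots\times\Omega_K$ be a product of finite sets. For $1\le b\le K$, the \emph{fiber} $F_b(x)$ consists of the points that agree with $x$ after position $b$.

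\begin{lemma}\label{le:stop}
Let $f,f'\ge0$ be functions on $\Omega$. For each $b$ and each $y$ with $f(y)>0$, let at most a fraction $\rho<1$ of $\Omega_b$ be declared \emph{bad for $y$}. Suppose that every $x$ has at least $K/2$ indices $b\ge1$ with
\[
 \avg_{y\in F_b(x)}f(y)\mathbf 1\{x_b\text{ is not bad for }y\}\le\avg_{F_b(x)}f' .
\]
Then $(1-\sqrt\rho)\avg f\le\avg f'+2^K\rho^{K/4}\max f$.
\end{lemma}
\begin{proof}
Call $b$ unlucky for $x$ if the points for which $x_b$ is bad carry more than a fraction $\sqrt\rho$ of the mass of $f$ on $F_b(x)$. This depends only on $x_b,\dots,x_K$. Given $x_{b+1},\dots,x_K$, it has probability at most $\sqrt\rho$, by Markov's inequality. So at most a fraction $2^K\rho^{K/4}$ of the points have $K/2$ or more unlucky indices. Every other point lies in a fiber on which $(1-\sqrt\rho)\avg f\le\avg f'$. Fibers are nested or disjoint, so we may sum over the maximal such fibers.
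\end{proof}

\section{Incompressibility of the kernel lattice}\label{sec:ent}
Let $V,\Lambda,G,\Delta,g_j$ be associated with $B$. Suppose $B$ has full rank, and let $J$ be a sequence of $m$ distinct columns. In a chart, the vectors $g_j$, $j\in J$, form a sequence $z_1,\dots,z_m\in\Q^k$.

A \emph{test} consists of a block length $\kappa\in\{1,d\}$ and a rule that assigns a finite set $\cX\subset(\Q^k)^\kappa$ to each sequence in $\Q^k$ of length divisible by $\kappa$. The test \emph{catches} a block $(z_{b\kappa+1},\dots,z_{b\kappa+\kappa})$ if the block lies in the set $\cX$ assigned to $z_1,\dots,z_{b\kappa}$, and
\[
 |\cX|\le\bigl(\Delta\exp(-n^{0.97})\bigr)^\kappa .
\]
Given a family of tests, call $(B,J)$ \emph{generic} if $B$ has full rank and, in every chart, every test catches blocks of total length less than $m/10$.

\begin{proposition}\label{pr:inc}
Fix a family of at most $\exp(mn^{0.96})$ tests. With probability at least $1-\exp(-n^{1.01})$, either $B$ has deficient rank or $(B,J)$ is generic for all but a fraction $n^{-20}$ of the sequences $J$.
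\end{proposition}

We will condition on failure and estimate one entropy in two ways. For the rest of this section, $B$ has a law $\nu$ with three properties. It is invariant under permutations and sign changes of rows and of columns. It is supported on tame matrices. Its relative entropy with respect to the uniform law is at most $2n^{1.01}$.

Border $B$ by a set $R_*$ of $r$ fresh rows and a set $C_*$ of $r$ fresh columns, all with independent uniform signs. Call the result $\cA$. A superscript $+$ refers to the kernel of $B$ with the fresh columns appended.

\subsection{Marked kernels}
Choose a set $\cR$ of $a$ rows and a set $\cC$ of $b$ columns of $B$. We call these, and the fresh ones, \emph{used}. Mark a set $P\subset\cR$ of $p$ rows and a set $Q\subset\cC$ of $q$ columns. Let $W$ be the kernel of the submatrix with rows $\cR\setminus P$ and columns $\cC\cup C_*$. The \emph{marked kernel} is the random subspace
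\[
 \Pi=\bigl\{\bigl(x_{Q\cup C_*},\,(\cA x)_{P\cup R_*}\bigr):x\in W\bigr\}.
\]
Its entropy depends only on the four sizes, and we denote it by $\cE(a,b;p,q)$.

A pair $(z,y)$ annihilates $\Pi$ exactly when $y$ extends to a combination of the rows in $\cR\cup R_*$ that equals $-z$ on $Q\cup C_*$ and vanishes on $\cC\setminus Q$. Up to order and signs, $\Pi^\perp$ is therefore the marked kernel of $\cA^\top$. Thus $\cE$ may be computed from either $\cA$ or its transpose.

\begin{lemma}\label{le:ent}
$\cE(n-k,n;0,m)\ge m\,\E\log\Delta^+-mn^{0.955}$.
\end{lemma}

Put $S=\lfloor n^{0.95}\rfloor$. At \emph{level} $l\in[0,S]$ we take $a=n-k-l$ and $b=n-l$. Fix $l$ and $p<2r$, and let $\Pi_q$ be the marked kernel with the first $q\ge k$ columns marked.

By tameness, except with probability $e^{-\sqrt n}$, the submatrix with rows $\cR\cup R_*$ and the last $b-k$ columns of $\cC$ has full transpose. On this event the map $W\to\Pi_k$ is injective, so every linear functional on $W$ is a functional on $\Pi_k$. Off the event we replace all functionals by zero. In Sections 3.1--3.3, $g_j$ denotes the functional $x\mapsto x_j$. Then $\Pi_q$ may be identified with $(\Pi_k,g_{k+1},\dots,g_q)$. Every entropy here is $O(n^2)$, so the exceptional event changes each one by $O(1)$.

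Let $y$ be an integer vector with $|y|\le n^{10}$. The used rows generate the parity lattice on the last $b-k$ columns of $\cC$, and the unmarked rows vanish on $W$. So $2\langle y,\cdot\rangle$ is an integer combination of the coordinate functionals of $\Pi_k$. By the singular value bound in the definition of fullness, it is also a real combination of them with coefficients at most $n^C$. These two conditions and \eqref{eq:count} show that
\begin{equation}\label{eq:card}
 \langle y,\cdot\rangle\text{ lies in a set determined by $\Pi_k$, of size at most }n^{C\dim W}\Delta_W\le e^h .
\end{equation}
Here $\Delta_W$ is the covolume of the integer lattice in $W$, and $\dim W\le5r$.

The same construction applies to $\cA^\top$ whenever $a\le b$ and $q\le2m$. There we start with no marked rows, and use that the submatrix with rows $\cR$ and columns $\cC\cup C_*$ is full. The kernel has dimension at most $3m$, so the bound $e^h$ in \eqref{eq:card} still holds.

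\subsection{One step}
Let $l\ge1$, $r\le p<2r$, $m\le q<2m$ and $L=\lceil3\log_2n\rceil$. Let $Z=Z_1,Z_2,\dots$ be the functionals of $\min(L,l)$ unused rows, and let $\mathbf Z$ be their tuple. In this subsection $g,g_0,g_1,g_2,g_3$ are the functionals of distinct unmarked columns of $\cC$. \emph{All entropies and informations in this subsection are conditional on $\Pi_q$.} Define
\[
 \gap=H(Z)-H(g),\qquad \iota=\mathrm I(g_0;\mathbf Z,g_1,g_2,g_3),\qquad \epsilon=m+\iota+h\sqrt{n^{1.01}/(lq)} .
\]
By exchangeability, we may take $g_1,g_2,g_3$ to be the last three columns and $g_0$ to be column $q+1$. The chain rule and \eqref{eq:card} then give
\begin{equation}\label{eq:pin}
 \avg_{m\le q<2m}\iota\le(L+3)h/m .
\end{equation}

\begin{lemma}\label{le:step}
For an absolute constant $C_1$, put $\chi=\gap+C_1\epsilon$.
\begin{enumerate}
\item[(a)] $\chi\ge\epsilon$.
\item[(b)] If $l\ge L$, then $H\bigl(\sum_{i=1}^L2^{i-1}Z_i\bigr)\le H(g)+CL\chi$.
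\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Three entries are almost free.} By the \emph{deficit} of some entries given others, we mean the number of those entries times $\log2$, minus their conditional entropy under $\nu$. The deficits of successive rows of $B$ are nondecreasing, by exchangeability, and their sum is at most $2n^{1.01}$. So the row $\xi$ that defines $Z$ has deficit at most $2n^{1.01}/l$ given the used submatrix.

Reveal the entries of $\xi$ in $\cC$ so that those in $Q$ come last, and the three entries $\xi_1,\xi_2,\xi_3$ in the columns of $g_1,g_2,g_3$ come just before them. The successive deficits are again nondecreasing. Hence each of these three entries has deficit at most $2n^{1.01}/(lq)$. Consider the joint law of the used submatrix and the entries of $\xi$ outside $Q$. By Pinsker's inequality, replacing $\xi_1,\xi_2,\xi_3$ by independent signs moves this law by at most $\vartheta=C\sqrt{n^{1.01}/(lq)}$ in total variation.

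By \eqref{eq:card} and Fano's inequality, such a change moves the conditional entropy of a functional by at most $\vartheta h+1$. Given $\Pi_q$, the contribution to $Z$ of the entries in $Q$ has entropy at most $q$. We can therefore flip any of the three entries:
\begin{equation}\label{eq:flip}
 H\Bigl(Z-2\sum_{i\in F}\xi_ig_i\Bigr)\le H(Z)+C\epsilon\qquad(F\subset\{1,2,3\}).
\end{equation}

\step{Proof of (a).} Put $\Sigma=\sum_{i\le3}\xi_ig_i$. Then
\[
 H(Z-2\Sigma)\ge H(\Sigma\mid Z)\ge H(\Sigma)-3\iota-3 .
\]
Changing the sign of an unmarked column preserves $\Pi_q$ and $\mathbf Z$ and negates one $g_i$. So the sum of the $g_i$ with independent signs has the same conditional law as $\pm g_1\pm g_2\pm g_3$ for any fixed signs. Using the total variation bound once more, we obtain
\begin{equation}\label{eq:three}
 H(g)-\iota\le H(g_1\pm g_2\pm g_3)\le H(Z)+C\epsilon .
\end{equation}
The first inequality follows by conditioning on $g_2,g_3$. This proves (a). It also shows that every signed sum of two or three distinct $g_i$ has entropy at most $H(g)+C\chi$.

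\step{Proof of (b).} For any random vectors $U,U',Y$,
\begin{equation}\label{eq:ruzsa}
 H(U+U')\le H(U+Y)+H(U'-Y)-H(Y\mid U,U').
\end{equation}
This is submodularity: each of $(U+Y,U'-Y)$ and $(U,U')$ determines $U+U'$, and together they determine $(U,U',Y)$.

Let $U,U'$ be both rational combinations of the $Z_i$, or both multiples of $g_0$. Put $\|U\|=H(U+g)-H(g)$. This does not depend on the choice or the sign of $g$. Two uses of \eqref{eq:ruzsa} give
\begin{align*}
 H(U+U'+g_1)&\le H(U+g_2)+H(U'+g_1-g_2)-H(g)+\iota,\\
 H(U'+g_1-g_2)&\le H(U'+g_3)+H(g_1-g_2-g_3)-H(g)+\iota .
\end{align*}
Hence $\|U+U'\|\le\|U\|+\|U'\|+C\chi$. In particular $\|2g_0\|\le C\chi$. Dilation preserves entropy, so \eqref{eq:ruzsa} with $Y=2g_2$ gives
\[
 \|2U\|\le\|U\|+\|2g_0\|+\iota\le\|U\|+C\chi .
\]
Finally, take $Y=-\xi_1g_1$ in \eqref{eq:ruzsa}:
\[
 H(Z/2+g_0)\le H(Z/2-\xi_1g_1)+H(g_0+\xi_1g_1)-H(g)+\iota+1 .
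\]
The first term on the right is bounded by \eqref{eq:flip}. The second is at most $H(g_0+g_1)+1$, by the sign symmetry of $g_0$. So $\|Z_i/2\|\le C\chi$ for every $i$. Horner's rule now gives $\|\frac12\sum_i2^{i-1}Z_i\|\le CL\chi$. Since $H(U)\le H(U+g)+\iota$, part (b) follows.
\end{proof}

\subsection{Proof of Lemma~\ref{le:ent}}
\step{The two trades.} Marking one more column reveals $g$. Adding one marked row reveals $Z$. Hence
\[
 \cE(a+1,b;p+1,q)-\cE(a,b;p,q+1)=\gap+O(1).
\]
Now apply the same construction to the transpose, with $a+1$ rows and $b$ columns used. This gives
\[
 \cE(a+1,b+1;p,q+1)-\cE(a+1,b;p+1,q)=\gap'+O(1).
\]
The proof of Lemma~\ref{le:step}(a), with $p$ in place of $q$, gives $\gap'\ge-C\epsilon'$. Here
\[
 \epsilon'=r+\iota'+h\sqrt{n^{1.01}/(lp)},\qquad \avg_{r\le p<2r}\iota'\le(L+3)h/r .
\]
Let $\bar\cE(l)$ be the average of $\cE(n-k-l,n-l;p,q+1)$ over $r\le p<2r$ and $m\le q<2m$. Adding the two identities,
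\begin{equation}\label{eq:chain}
 \bar\cE(l-1)-\bar\cE(l)\ge\avg\chi-C\avg(\epsilon+\epsilon'),\qquad \sum_{l=1}^S\avg(\epsilon+\epsilon')\le CSm .
\end{equation}
The last bound follows from \eqref{eq:pin}, since $SLh/r$ and $h\sqrt{Sn^{1.01}/r}$ are $o(Sm)$.

\step{The top level.} Apply \eqref{eq:card} to $\cA^\top$ for the marked rows, and to $\cA$ for the marked columns after the first $m$. This gives
\begin{equation}\label{eq:top}
 \cE(n-k,n;p,q+1)\le\cE(n-k,n;0,m)+(q+1-m)(\E\log\Delta^++Cr\log n)+Crh .
\end{equation}
Also $\cE(n-k,n;0,m)\le Cmh$, because it suffices to name $G^+$ and $m+2r$ of its points in a chart. Thus $\bar\cE(0)\le Cmh$. Since $\chi\ge0$, \eqref{eq:chain} yields a level $l\in[S/2,S]$ with
\begin{equation}\label{eq:good}
 \avg\chi\le Cmh/S,\qquad \bar\cE(0)\ge\bar\cE(l)-CSm .
\end{equation}

\step{Binary sums of rows are equidistributed.} Work at this level. Let $D$ be the submatrix whose kernel is $W$, with $a'=a-p$ rows. It is full except with probability $e^{-\sqrt n}$. Let $\mathcal M$ be the lattice of integer points in its row space. By Cauchy--Binet, the projection of $\mathcal M$ to some $a'$ coordinates has index at least $n^{-Cr}\Delta(D)$ in $\Z^{a'}$. This projection contains $a'$ independent sign vectors, so it has a fundamental domain inside $[-a',a']^{a'}$.

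Suppose for a moment that the $L$ rows were uniform. Their binary sum would be $2y+(1,\dots,1)$, with $y$ uniform in an integer box of side $2^L\ge n^3$. The functional $\sum_i2^{i-1}Z_i$ determines $y$ modulo $\mathcal M$. Each of its values would therefore have probability at most
\[
 (1+2a'2^{-L})^{a'}\,n^{Cr}/\Delta(D)\le n^{Cr}/\Delta(D).
\]
Under $\nu$, the $L$ rows have deficit at most $CLn^{1.01}/S$ given the used submatrix. By the data processing inequality,
\[
 H\Bigl(\sum_i2^{i-1}Z_i\Bigm|\Pi_q\Bigr)\ge\E\log\Delta(D)-Cr\log n .
\]
Appending a column to a full matrix keeps it full, and by \eqref{eq:full} multiplies $\Delta$ by at most $n^4$. Appending a row multiplies $\Delta$ by at most the length of that row. Restoring first the columns and then the rows of $B$, we get $\Delta^+\le n^{CS}\Delta(D)$. Lemma~\ref{le:step}(b) now gives
\[
 H(g\mid\Pi_q)\ge\E\log\Delta^+-CS\log n-CL\chi .
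\]

\step{Conclusion.} The entropy $H(g\mid\Pi_{q'})$ is nonincreasing in $q'$. Hence
\[
 \cE(a,b;p,q+1)\ge(q+1-k)\,H(g\mid\Pi_q)-O(1).
\]
Average over $p$ and $q$, and combine the result with \eqref{eq:good} and \eqref{eq:top}. The errors add up to at most $C(mS\log n+m^2Lh/S+rh)\le mn^{0.955}$. \qed

\subsection{Proof of Proposition~\ref{pr:inc}}
Close the family under sign changes of $z_1,\dots,z_m$, at the cost of a factor $2^m$. The set of matrices $B$ for which the conclusion fails is then invariant under signed permutations of rows and columns. Suppose its probability exceeds $\exp(-n^{1.01})$, and let $\nu$ be uniform on its tame members. By Lemma~\ref{le:tame}, $\nu$ has the three required properties.

Let $J$ be uniform and independent of $\cA$. The kernel marked at $J$ has entropy $\cE(n-k,n;0,m)$. For every $B$ in the support of $\nu$, the nongeneric sequences have density at least $n^{-20}$. The Hamming distance from $J$ to this set has subgaussian tails at scale $\sqrt m$, by the bounded differences inequality for permutations \cite{mau}. So with probability at least $1-n^{-20}$, some nongeneric $J'$ differs from $J$ in at most $\sqrt m\log n$ places.

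The projection $T:V^+\to V$ sends $g_j^+$ to $g_j$. Its kernel is spanned by the $g_j^+$ with $j\in C_*$. Fix a chart of $V^+$, which has dimension $k+r$. All $g_j^+$ lie in $\mathcal B=G^+\cap[-1,1]^{k+r}$, and $|\mathcal B|\le3^{k+r}\Delta^+$.

By \eqref{eq:count}, $G\cap\BB_{2n}$ has at least $\Delta$ points. After reduction modulo the rows of $B$, each of them is the projection of an integer vector of norm at most $n^2$. Each therefore lifts to a point of $G^+$ with coordinates at most $n^3$. The translates of one fiber of $T$ in $\mathcal B$ by these lifts are disjoint. Hence every such fiber has at most $n^{Cr}\Delta^+/\Delta$ points.

We describe the marked kernel in four stages. The cost of a choice is the logarithm of the number of options left by the earlier choices.
\begin{enumerate}
\item Name $G^+$, the projections of the fresh rows and columns, and the $k$ vectors $\pm g_j^+$ that define the offending chart of $V$. This determines $T$ in coordinates and costs $Crh$.
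\item Name the offending test and the blocks it catches. This costs $2mn^{0.96}$.
\item Name the $g_j^+$, $j\in J'$, in order. A vector outside the caught blocks costs at most $\log\Delta^++Cr$. A caught block projects into the set $\cX$ determined by the earlier vectors. It therefore costs at most $\kappa(\log\Delta^++Cr\log n-n^{0.97})$.
\item Correct the places where $J$ differs from $J'$. This costs $Ch\sqrt m\log n$.
\end{enumerate}
If there is no such $J'$, name the vectors for $J$ directly. Entropy is at most the expected cost, so
\[
 \cE(n-k,n;0,m)\le m\,\E\log\Delta^+-mn^{0.97}/11+Cmn^{0.96}.
\]
This contradicts Lemma~\ref{le:ent}. \qed

\section{Few corners share a frequency}\label{sec:res}
From now on $A$ is uniform again. Fix $B$ of full rank, a chart, and a sequence $J$, which we relabel as $1,\dots,m$. Fix also the entries of the last $k$ rows outside $J$. The remaining entries form the \emph{corner} $x\in\{\pm1\}^{k\times m}$, with columns $x_j$. Let $A_x$ be the resulting matrix, and let $M_x:V\to\R^k$ be the restriction of its last $k$ rows to $V$. The rows of $M_x$ are vectors of $G$ of length at most $\sqrt n$, and
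\begin{equation}\label{eq:update}
 M_y=M_x+\sum_j(y_j-x_j)g_j^\top .
\end{equation}

Each test below is built from \emph{advice}. The \emph{basic advice} consists of the lattice $G$ and the Euclidean inner product, both written in the chart, together with a base corner $x$ and the matrix $M_x$. It determines $\Lambda$ and $\Delta$. The inner products $\langle g_i,g_j\rangle$ are rationals with denominator $\Delta^2$, so the basic advice takes at most $\exp(Ck^2h+km)\le\exp(n^{1.5})$ values. Our family contains one test for every value of the advice, with empty sets when the advice is meaningless. In Sections~\ref{sec:res} and~\ref{sec:flat}, ``generic'' refers to the family of all tests constructed in these two sections.

Let $M$ be any map $V\to\R^k$ with rows in $G$. For a subspace $E\subset\R^k$ put $V_E=M^{-1}(E)$. For a direction $\eta$, call $(M,\eta)$ \emph{admissible} if the following hold.
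\begin{enumerate}
\item[(A1)] $V_{\R\eta}$ is a line, and the primitive vector of $\Lambda$ on it has norm at least $\lambda$.
\item[(A2)] If $E\ni\eta$ is spanned by at most $d+1$ directions, then $\Lambda\cap V_E$ has fewer than $d/2$ independent vectors of norm at most $\lambda$.
\end{enumerate}
For $\omega\in V$, an admissible pair is \emph{$\omega$-resonant} if some $v\in V_{\R\eta}$ satisfies
\[
 \lambda\le|v|\le N,\qquad \dist(v,\omega+\Lambda)\le e^{-k}.
\]
Both notions are unchanged when $M$ is replaced by $M+\eta z^\top$ with $z\in G$. Let $\mathcal W$ be the set of points whose chart coordinates lie in $n^{-1}e^{-k}\Z\cap[-nN,nN]$. It has at most $e^{Ckh}$ elements, and it comes within $e^{-k}/2$ of every point of $\BB_N$.

\begin{proposition}\label{pr:res}
Let $(B,J)$ be generic. Fix a direction $\eta$, a point $\omega\in\mathcal W$, and the last $m/2$ columns of the corner. Then $(M_y,\eta)$ is $\omega$-resonant for at most a fraction $N^{-3}$ of the remaining corners $y$.
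\end{proposition}

We first count resonances when $d$ of the vectors $g_j$ are replaced by arbitrary lattice points.

\begin{lemma}\label{le:count}
Let $M^0$ have rows in $G\cap\BB_{\sqrt n}$, and let $\eta,\eta_1,\dots,\eta_d$ be linearly independent directions. For at most $N^{-8}\Delta^d$ tuples $z\in(G\cap\BB_1)^d$, the matrix $M=M^0+\sum_i\eta_iz_i^\top$ makes $(M,\eta)$ $\omega$-resonant.
\end{lemma}
\begin{proof}
Let $E$ be the span of the $d+1$ directions. The space $V_E$ does not depend on $z$. We may assume that some tuple is resonant. Then $\Lambda_E=\Lambda\cap V_E$ has rank at most $d+1$ and satisfies (A2). Its successive minima are at least one. By Henk's theorem,
\begin{equation}\label{eq:coset}
 \text{a coset of $\Lambda_E$ has at most }C^dR^{d+1}\lambda^{-d/2}\text{ points in $\BB_R$, for }R\ge\lambda/2 .
\end{equation}

Take a resonant tuple, and let $w$ be the primitive vector in (A1). Let $M_i$ be the rows of $M$, and let $\eta(i)$ be the coordinates of $\eta$. The vectors $\eta(i)M_{i'}-\eta(i')M_i$ lie in $G$, have norm at most $4n$, and span $w^\perp$. The lattice $G\cap w^\perp$ thus has covering radius at most $4kn$, and its covolume is $|w|/\Delta$. Consequently
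\begin{equation}\label{eq:level}
 \text{each level set of $\langle\cdot,w\rangle$ has at most }n^{Ck}\Delta/|w|\text{ points in }G\cap\BB_1 .
\end{equation}

\step{A short primitive vector.} Suppose $|w|\le N$. Since the directions are independent, the condition $Mw\in\R\eta$ determines every $\langle z_i,w\rangle$ from $w$. So each $w\in\Lambda_E$ accounts for at most $(n^{Ck}\Delta/|w|)^d$ tuples.

\step{A long primitive vector.} Suppose $|w|>N$. Take $v$ as in the definition of resonance, and $v'\in\omega+\Lambda$ within $e^{-k}$ of it. A Gram determinant bound shows that an integer vector outside the span of $j$ independent directions has distance at least $(2\sqrt k)^{-j}$ from that span. For $j\le d+1$ this is much larger than $n^2e^{-k}$. We use this fact twice.

First, the difference of two possible points $v'$ is a vector of $\Lambda$ whose image under $M^0$ is an integer vector within $n^2e^{-k}$ of $E$. That image lies in $E$. So all possible $v'$ lie in one coset of $\Lambda_E$.

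Second, $Mv'$ is within $n^2e^{-k}$ of $\R\eta$. This confines each $\langle z_i,v'\rangle$ to an interval of length one that depends only on $v'$. For a given $v'$, fix one resonant tuple leading to it, with its vectors $v$ and $w$. For every tuple leading to $v'$, each $\langle z_i,v\rangle$ lies in a fixed interval of length two. The integer $\langle z_i,w\rangle$ then takes at most $3|w|/|v|$ values. By \eqref{eq:level}, $v'$ accounts for at most $(n^{Ck}\Delta/|v'|)^d$ tuples.

In both cases, sum over dyadic ranges of the norm between $\lambda/2$ and $2N$ using \eqref{eq:coset}. The total is at most $n^{Ckd}N\lambda^{-d/2}\Delta^d\le N^{-8}\Delta^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:res}]
Divide the first $m/2$ columns into $K=m/(2d)$ blocks of length $d$. We apply Lemma~\ref{le:stop} with trivial $\Omega_0$, and with $f(y)$ the indicator that $(M_y,\eta)$ is $\omega$-resonant. A value $(x_j)$ of a block is bad for $y$ if $\eta$ and the $d$ vectors $y_j-x_j$ are linearly dependent. A subspace of dimension $i$ contains at most a fraction $2^{i-k}$ of any translate of $\{\pm1\}^k$. So we may take $\rho=2^{-k/2}$.

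The advice for our test is the basic advice together with $\eta$ and $\omega$. Fix the base corner $x$ and a block $b$. For $y\in F_b(x)$, let $M_y(z)$ be \eqref{eq:update} with the $d$ vectors $g_j$ of block $b$ replaced by $z\in(G\cap\BB_1)^d$. This function of $z$ is determined by the advice and the earlier $g_j$. Let $\cX$ consist of those $z$ for which more than a fraction $N^{-4}$ of the $y\in F_b(x)$ have both $(M_y(z),\eta)$ $\omega$-resonant and $x_b$ not bad. Blocks in the second half get the empty set.

By Lemma~\ref{le:count} and Markov's inequality, $|\cX|\le N^{-4}\Delta^d\le(\Delta\exp(-n^{0.97}))^d$. Since $(B,J)$ is generic, fewer than $m/(10d)\le K/2$ of the true blocks lie in their sets $\cX$. So Lemma~\ref{le:stop} applies with $f'=N^{-4}$. Its remainder is $2^{K-kK/8}$, and $kK\asymp n^{1.07}$. The claim follows.
\end{proof}

\section{Flatness at super-exponential scales}\label{sec:flat}
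Write $\pi(\tau)=\PP(0<\smin(A)\le\tau)/\tau$.

\begin{proposition}\label{pr:flat}
For $\tau,\tau'\in[\tau_*,\tau_0]$, one has $\pi(\tau)\le(1+Cn^{-10})\pi(\tau')+Cn^{-20}$.
\end{proposition}

A change in one column of the corner moves $\pm1/|A^{-1}\eta|$ linearly in $g_j$. We first show that the ratio of $\smin(A)$ to this quantity can be read from coarse information.

\subsection{The smallest singular value in one direction}
Let $Y$ consist of the last $k$ rows of $A$, and let $M=Y|_V$. Write $B^\dagger$ for the pseudoinverse of $B$, and put $\Gamma=\mathrm{Id}+YB^\dagger(YB^\dagger)^\top$.

\begin{lemma}\label{le:geom}
Suppose $0<\smin(A)\le\delta^4$ and $\smin(B)\ge n^{-2}$. Let $\|\widetilde M-M\|\le\delta^4$, $\|\widetilde\Gamma-\Gamma\|\le n^{-20}$ and $s_2(\widetilde M)\ge\delta^2$. Let $\tilde u$ be a unit least left singular vector of $\widetilde M$. For a direction $\eta$, put $\beta=|\langle\tilde u,\eta\rangle|/\langle\tilde u,\widetilde\Gamma\tilde u\rangle^{1/2}$. Then
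\[
 \smin(A)\,|A^{-1}\eta|=(1+O(n^{-20}))\beta+O(n^C\delta^2).
\]
\end{lemma}
\begin{proof}
In block form, $A^{-1}=(B^\dagger,0)+M^{-1}(-YB^\dagger,\mathrm{Id})$. Let $s'=\smin(M)$, with unit left singular vector $u_0$. The inverse $M^{-1}$ differs from its leading rank-one part by $O(\delta^{-2})$ in norm. Also $\|(-YB^\dagger,\mathrm{Id})\|\le n^3$. Therefore
\[
 \frac1{\smin(A)}=\frac{\langle u_0,\Gamma u_0\rangle^{1/2}}{s'}+O(n^3\delta^{-2}),\qquad
 |A^{-1}\eta|=\frac{|\langle u_0,\eta\rangle|}{s'}+O(n\delta^{-2}).
\]
This gives the formula with $u_0,\Gamma$ in place of $\tilde u,\widetilde\Gamma$. It also gives $s'\le Cn^3\delta^4$. Hence $|M^\top\tilde u|\le Cn^3\delta^4$, and so $\tilde u=\pm u_0+O(n^3\delta^2)$. Since the eigenvalues of $\Gamma$ lie in $[1,n^6]$, the claim follows.
\end{proof}

To cover the matrices excluded by the lemma, put $\tau_1=n\tau_0/\delta$. Let $\mathcal Q$ be the event that $A$ is singular, or that both of the following hold for some $i\in I$.
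\begin{itemize}
\item Row $i$ is within distance $\tau_1$ of the span of the other rows.
\item Either $\smin(B)<n^{-2}$, or the other rows have least singular value at most $2\delta^2$.
\end{itemize}
The second condition does not involve row $i$. Since $\tau_0=e^{-o(n)}$, Proposition~\ref{pr:RV} gives
\begin{equation}\label{eq:Q}
 \PP(\mathcal Q)\le Ck\tau_1(e^{-k}+n\delta^4)+Cke^{-cn}\le n^{-20}\tau_0 .
\end{equation}

\subsection{The test}
Fix $\tau$ and $\tau'$. Choose smooth even functions $\psi^\pm:\R\to[0,1]$ with second derivatives $O(n^{20})$. The function $\psi^+$ equals one for $|t|\le1+n^{-10}$ and vanishes for $|t|\ge1+2n^{-10}$. The function $\psi^-$ is supported in $n^{-10}\le|t|\le1-n^{-10}$. We arrange that $a_\psi=\int\psi^+/\int\psi^-=1+O(n^{-10})$.

Work in the setting of Section~\ref{sec:res}, with base corner $x$. Add three items to the basic advice:
\begin{itemize}
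\item the chart coordinates of $g_1,\dots,g_m$, to within $\delta^5$;
\item whether $\smin(B)\ge n^{-2}$;
\item if so, the Gram matrix, to within $n^{-30}$, of the images under $(B^\dagger)^\top$ of $e_1,\dots,e_m$ and of the last $k$ rows of $A_x$.
\end{itemize}
These take at most $\exp(Cmkn^{0.15}+Cm^2\log n)$ values. Together with those of Section~\ref{sec:res}, there are thus fewer than $\exp(mn^{0.96})$ tests. For every corner $y$, the advice yields a matrix $\widetilde M_y$ and, when $\smin(B)\ge n^{-2}$, a matrix $\widetilde\Gamma_y$, with the accuracy required in Lemma~\ref{le:geom}. Call $y$ \emph{regular} if $\smin(B)\ge n^{-2}$ and $s_2(\widetilde M_y)\ge\delta^2$.

The block length is one, and the first $m/2$ positions get the empty set. Fix $j>m/2$, and let $F$ be the set of corners that agree with $x$ after column $j$. For $y\in F$ put $\eta=y_j-x_j$. Let $M_y(z)$ be \eqref{eq:update} with $g_j$ replaced by $z$. If $\eta\neq0$ and $(M_y,\eta)$ is admissible, let $v_y$ be a unit vector spanning $V_{\R\eta}$. Then
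\[
 M_y(z)v_y=\ell_y(z)\,\eta,\qquad \ell_y(z)=\ell_y(0)+\langle z,v_y\rangle .
\]
For regular $y$, let $\beta_y$ be the number $\beta$ of Lemma~\ref{le:geom}. For admissible pairs define
\[
 \Psi_y(\ell)=\begin{cases}
 \dfrac{\psi^+(\beta_y\ell/\tau)}{\tau}-a_\psi\dfrac{\psi^-(\beta_y\ell/\tau')}{\tau'}&\text{if $y$ is regular and }\beta_y\ge\delta/2,\\[8pt]
 \dfrac{\psi^+(\delta\ell/\tau)}{\tau}-\dfrac{\psi^+(\delta\ell/\tau_0)}{\tau_0}&\text{if $y$ is not regular.}
 \end{cases}
\]
In all other cases put $\Psi_y=0$. All of these objects are determined by the advice and $g_1,\dots,g_{j-1}$. The set assigned by the test is
\[
 \cX=\Bigl\{z\in G\cap\BB_1:\ \avg_{y\in F}\Psi_y(\ell_y(z))>n^{-20}\Bigr\}.
\]

\begin{lemma}\label{le:var}
If $(B,J)$ is generic, then $|\cX|\le N^{-1/2}\Delta$.
\end{lemma}
\begin{proof}
\emph{Low and high frequencies.} Each $\Psi_y$ has integral zero and is supported in $[-\tau_1,\tau_1]$. It satisfies $\|\Psi_y\|_1\le C/\delta$ and $\|\Psi_y''\|_1\le n^C\tau_*^{-2}$. Therefore
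\[
 \int_{|\theta|\le\lambda}|\widehat\Psi_y|\le C\lambda^2\tau_1/\delta=\frac{Cn}{\lambda\delta^2},\qquad \int_{|\theta|\ge N}|\widehat\Psi_y|\le n^CN^{-1/3}.
\]
Every $z\in\cX$ thus has $|\Phi(z)|\ge n^{-21}$, where
\[
 \Phi(z)=\avg_{y\in F}\int_{\lambda\le|\theta|\le N}\widehat\Psi_y(\theta)\,e^{2\pi i\theta\ell_y(z)}\,d\theta .
\]

\step{The second moment.} Choose a Schwartz function $\phi\ge0$ on $V$ such that $\phi\ge1$ on $\BB_1$, $\widehat\phi$ is supported in $\BB_{e^{-k}/2}$, and $\int\phi\le e^{Ck^2}$. A product of rescaled one-dimensional functions will do. By Poisson summation, $\sum_{z\in G}\phi(z)e^{2\pi i\langle z,\xi\rangle}$ has modulus at most $e^{Ck^2}\Delta$. It vanishes unless $\dist(\xi,\Lambda)\le e^{-k}/2$.

Expand $\sum_z\phi(z)|\Phi(z)|^2$ over the pairs $(y,\theta)$ and $(y',\theta')$, so that $\xi=\theta v_y-\theta'v_{y'}$. Fix $(y',\theta')$, and take $\omega\in\mathcal W$ within $e^{-k}/2$ of $\theta'v_{y'}$. A corner $y$ contributes only if $(M_y,y_j-x_j)$ is $\omega$-resonant. Fixing the last $m/2$ columns of $y$ fixes $y_j-x_j$. By Proposition~\ref{pr:res}, at most a fraction $N^{-3}$ of the corners $y$ contribute. Hence
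\[
 n^{-42}|\cX|\le e^{Ck^2}\Delta\,(CN/\delta)^2N^{-3}=e^{o(n)}\Delta/N.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pr:flat}}
Let $(B,J)$ be generic. For every base corner $x$, Lemma~\ref{le:var} shows that $g_j\in\cX$ for fewer than $m/10$ indices $j$. For all other $j>m/2$, writing $\ell_y=\ell_y(g_j)$, we have
\begin{equation}\label{eq:goodj}
 \avg_{y\in F}\Psi_y(\ell_y)\le n^{-20}.
\end{equation}
For an admissible pair, $A_yv_y=\ell_y\eta$. So $|\ell_y|=1/|A_y^{-1}\eta|$ when $A_y$ is invertible.

We apply Lemma~\ref{le:stop}, with $\Omega_0$ the first half of the corner and $K=m/2$ single columns after it. As functions of $A=A_y$, set
\[
 f=\frac{\mathbf 1_{\mathcal G_\tau}}{\tau},\qquad f'=a_\psi\frac{\mathbf 1\{0<\smin(A)\le\tau'\}}{\tau'}+\frac{\mathbf 1_{\mathcal Q}}{\tau_0}+n^{-20}.
\]
If $f(y)>0$, fix a diffuse unit least left singular vector $u$ of $A_y$. Declare a column $x_j$ bad for $y$ if $|\langle u_I,y_j-x_j\rangle|<\delta$. We may take $\rho=\exp(-n^{0.13})$.

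\step{The first term of $\Psi_y$.} Suppose $f(y)>0$ and $x_j$ is not bad for $y$. Then $\eta\ne0$, and $s=\smin(A_y)$ satisfies $s|A_y^{-1}\eta|\ge|\langle u,\eta\rangle|\ge\delta$. The space $V_{\R\eta}$ is the line through $A_y^{-1}\eta$. Its primitive vector $w$ is mapped to a nonzero integer multiple of $\eta/2$. So $|w|\ge|A_y^{-1}\eta|/2\ge\delta/(2\tau_0)\ge\lambda$. This is (A1), and soundness gives (A2).

If $y$ is regular, Lemma~\ref{le:geom} gives $\beta_y\ge\delta/2$ and $\beta_y|\ell_y|\le(1+n^{-10})\tau$. If it is not, we still have $\delta|\ell_y|\le\tau$. In both cases the first term of $\Psi_y(\ell_y)$ equals $1/\tau=f(y)$. For all other $y$ that term is nonnegative.

\step{The second term of $\Psi_y$.} Suppose this term is nonzero and $y$ is regular. Then $0<|\ell_y|\le2\tau'/\delta$. Any null vector of $A_y$ lies on the line $\R v_y$, so $A_y$ is invertible. Also $\smin(A_y)\le|\ell_y||\eta|\le\delta^4$. Lemma~\ref{le:geom} and the support of $\psi^-$ give $0<\smin(A_y)\le\tau'$.

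Suppose instead that $y$ is not regular. Then $|\ell_y|\le2\tau_0/\delta$. If $A_y$ is invertible, some $i\in I$ has $|A_y^{-1}e_i|\ge\delta/(4k\tau_0)$, so row $i$ is within $\tau_1$ of the span of the others. Moreover, either $\smin(B)<n^{-2}$ or $s_2(A_y)\le s_2(M_y)\le2\delta^2$. In the latter case, interlacing bounds the least singular value of the other rows by $2\delta^2$. Thus $A_y\in\mathcal Q$.

\step{Averaging.} In both cases the second term has modulus at most $f'(y)-n^{-20}$. So \eqref{eq:goodj} implies the hypothesis of Lemma~\ref{le:stop}. Since $Kn^{0.13}\asymp n^{1.03}$, we obtain
\[
 (1-\sqrt\rho)\avg f\le\avg f'+\exp(-n^{1.02}),
\]
where the averages are over the corner. This holds for all values of the remaining entries of the last $k$ rows.

Now take $J$ uniform and independent of $A$, and integrate over the event that $(B,J)$ is generic. The functions $f$ and $f'$ do not depend on $J$, and $f$ vanishes when $B$ has deficient rank. Proposition~\ref{pr:inc} gives
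\[
 (1-\sqrt\rho)(1-n^{-20})\bigl(\E f-\tau^{-1}\exp(-n^{1.01})\bigr)\le\E f'+\exp(-n^{1.02}).
\]
By Corollary~\ref{co:struct}, $\E f\ge(1-n^{-20})\pi(\tau)-n^{-\gamma n/6}/\tau$. By \eqref{eq:Q}, $\E f'\le a_\psi\pi(\tau')+2n^{-20}$. Since $\tau\ge\tau_*=n^{-\gamma n/600}$, the terms divided by $\tau$ are negligible. \qed

\section{Proof of the theorems}\label{sec:end}
\subsection{Proof of Theorem~\ref{th:flat}}
In the stated range, $t/\sqrt n$ and $t'/\sqrt n$ lie in $[\tau_*,\tau_0]$, because $c_0<\gamma/600$. Proposition~\ref{pr:RV}(a) gives $\pi(\tau_0)\le C\sqrt n$. Proposition~\ref{pr:flat} extends this bound to the whole interval. Now apply Proposition~\ref{pr:flat} in both orders and divide by $\sqrt n$. \qed

\subsection{Proof of Theorem~\ref{th:main}}
Put $t_1=\exp(-n^{0.98})$. He and Cheng \cite[Theorem 1.2]{hc} prove that, for absolute $c,\theta>0$ and large $n$,
\[
 \PP(X_n\le t)\le t\Bigl(1-\frac1{2n}+Cn^{-1.02}\Bigr)\qquad(e^{-cn}\le t\le n^{-\theta}).
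\]
Apply this at $t_1$. By Theorem~\ref{th:flat}, the same bound holds for $\PP(0<X_n\le t)$ on $[n^{-c_0n},t_1]$, with a larger $C$. It is at most $t$ for large $n$. For $t\ge t_1$, the inequality $\PP(X_n\le t)\le t$ is contained in \cite[Section 6.3]{hc} and in \cite[Theorem 1.1]{gong}. Below $n^{-c_0n}$ use monotonicity.

By \cite[Corollary 1.3]{sss}, $\PP(X_n\le t)=(1+o(1))t+O(e^{-cn})$ when $t\to0$. Since $\PP(X_n=0)\le e^{-cn}=o(t_1)$, the asserted asymptotic holds on $[t_1,\varepsilon_n]$ and at $t_1$. Theorem~\ref{th:flat} carries it down to $n^{-c_0n}$. \qed

\subsection{Proof of Corollary~\ref{co:mom}}
Theorem~\ref{th:main} and the bound $X_n\ge n^{-n/2}$ for invertible matrices give
\[
 \E[X_n^{-2c_0};X_n>0]\le C+n^{c_0n}\,\PP(0<X_n\le n^{-c_0n})\le C+1 .
\]
So for $p<2c_0$ the variables $X_n^{-p}\mathbf 1\{X_n>0\}$ are uniformly integrable. By Tao and Vu \cite{tv}, $\PP(X_n\le t)\to1-e^{-t-t^2/2}$, which identifies the limit. For the mean,
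\[
 \E[X_n^{-1};X_n>0]\ge\int_{n^{-c_0n}}^{1/n}\frac{\PP(0<X_n\le t)}{t^2}\,dt=(c_0-o(1))\,n\log n .\qed
\]

\begin{remark}
We have not optimized $c_0$, and $n_0$ is not computed. The determinant heuristic suggests that the linear law persists down to $n^{-(1/2+o(1))n}$. The entropy bound of Section~\ref{sec:ent} is essentially sharp, but Lemma~\ref{le:struct} and the second moment in Lemma~\ref{le:var} each lose a constant factor in the exponent. Whether $\PP(0<X_n\le t)\le t$ holds for every $t>0$ is not decided here.
\end{remark}

\end{document}
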